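\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\kk{\mathbf{k}}
\def\one{\mathbf{1}}
\def\lra{\longrightarrow}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\id{\mathrm{id}}
\def\ad{\mathrm{ad}}
\def\Cob{\mathrm{Cob}}
\def\sV{\mathrm{sVect}}
\def\Irr{\mathrm{Irr}}
\def\FP{\mathrm{FPdim}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\oa{\overline{\alpha}}

\title{Topological theories of exponential growth in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In dimension two, the universal construction has finite-dimensional state spaces exactly when the generating function of the theory is rational. We prove a counterpart in dimension three. Take an invariant of closed oriented 3-manifolds in characteristic zero, possibly with a framing anomaly, that is multiplicative under connected sum. Its state spaces grow at most exponentially with the genus if and only if it is a power of the order of the first homology group times the Reshetikhin--Turaev invariant of a ribbon fusion category. No TQFT axioms, semisimplicity or positivity are assumed. In particular, the Hennings and Lyubashenko invariants of all non-semisimple Hopf algebras and finite ribbon categories have this form.
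\end{abstract}

\maketitle
\tableofcontents

\section{Universal construction in three dimensions}\label{sec_intro}

Fix an algebraically closed field $\kk$ of characteristic zero. Unless we say otherwise, a link is a framed unoriented link in $S^3$. Write $|L|$ for the number of components of $L$, $A_L$ for its linking matrix, $\sigma(L)$ for the signature of $A_L$, and $M_L$ for the result of surgery on $L$. Let $U_p$ be the unknot with framing $p$, and let $\sqcup$ denote distant union.

By an \emph{invariant} we mean a $\kk$-valued function $\alpha$ on links that is unchanged by handle slides and by adding a distant copy of $U_1\sqcup U_{-1}$. By Kirby's theorem~\cite{Ki}, it is a function of the pair $(M_L,\sigma(L))$. Ordinary invariants of closed connected oriented 3-manifolds ignore the second entry, which is there to allow a framing anomaly. Call $\alpha$ \emph{multiplicative} if
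\[
\alpha(\emptyset)=1,\qquad \alpha(L\sqcup L')=\alpha(L)\alpha(L').
\]
In that case $\oa(M_L)=\alpha(U_1)^{-\sigma(L)}\alpha(L)$ depends only on $M_L$ and is multiplicative under connected sum.

Cut $S^3$ along the standard surface $\Sigma_g$ into handlebodies $V$ and $V'$. Pair links $L\subset V$ with links $L'\subset V'$ by $\alpha(L\cup L')$. The \emph{state space} $\alpha(\Sigma_g)$ is the vector space on the links in $V$, modulo the kernel of this pairing. Every connected oriented 3-manifold with boundary $\Sigma_g$ comes from surgery in $V$, so this is the universal construction of Blanchet, Habegger, Masbaum and Vogel~\cite{BHMV}. We say that $\alpha$ has \emph{exponential growth} if $\dim\alpha(\Sigma_g)\le C^{g+1}$ for some $C$ and all $g$.

Khovanov~\cite{Kh} studied the same construction one dimension lower. He showed, through Kronecker's theorem, that the state spaces are finite-dimensional exactly when the values on closed surfaces are the coefficients of a rational function. Most of these theories are not TQFTs. Their tensor categories were investigated in~\cite{KS,KOK}. Our aim is a classification of this kind in dimension three.

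\vspace{0.07in}

There are two basic examples. Let $\cM$ be a ribbon fusion category, and let $F_{\cM}(L)$ be the invariant of $L$ with every component colored by $\Omega=\sum_{X\in\Irr\cM}\dim(X)X$. Suppose that the Gauss sums $F_{\cM}(U_{\pm1})$ are nonzero, as they are for modular $\cM$, and choose $D$ with $D^2=F_{\cM}(U_1)F_{\cM}(U_{-1})$. Then
\[
\tau_{\cM}(L)=D^{-|L|}F_{\cM}(L)
\]
is the \emph{Reshetikhin--Turaev invariant}~\cite{RT,Br}. The second example is
\[
h(L)=(\sqrt{-1})^{|L|}\det A_L,\qquad \overline{h}(M)=|H_1(M)|,
\]
where $|H_1(M)|$ is the order of $H_1(M;\mathbb{Z})$, taken to be $0$ if the group is infinite. These two examples account for all the others.

\begin{theorem}\label{thm_main}
For a multiplicative invariant $\alpha$ the following are equivalent:
\begin{enumerate}
\item $\alpha$ has exponential growth.
\item $\alpha=h^m\tau_{\cM}$ for an integer $m\ge0$ and a ribbon fusion category $\cM$ with nonzero Gauss sums. In particular,
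\[
\oa(M)=|H_1(M)|^m\,\overline{\tau}_{\cM}(M)
\]
for every closed connected oriented 3-manifold $M$.
\end{enumerate}
The integer $m$ is unique, and $m=0$ if and only if $\oa(S^1\times S^2)\ne0$. One can choose $\cM$ so that its only transparent simple objects are $\one$ and an invertible object $\Pi$ of dimension $-1$ and twist $1$.
\end{theorem}

The main application is to non-semisimple invariants. Hennings~\cite{He} built a 3-manifold invariant from the integral of a finite-dimensional unimodular ribbon Hopf algebra. Lyubashenko~\cite{Ly} extended the construction to finite unimodular ribbon categories. In both cases one assumes that the values on $U_{\pm1}$ are nonzero, and rescales the integral so that their product is $1$.

\begin{theorem}\label{thm_hennings}
Every Hennings or Lyubashenko invariant over $\kk$ has the form $|H_1(M)|^m\,\overline{\tau}_{\cM}(M)$ for a ribbon fusion category $\cM$. One has $m>0$ exactly when the given algebra or category is not semisimple.
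\end{theorem}

So, on closed manifolds, the only thing these invariants add to the semisimple ones is the order of $H_1$. On integral homology spheres each of them is a Reshetikhin--Turaev invariant.

It was known that non-semisimple invariants vanish when $b_1(M)>0$, see~\cite{Oh,Ke2}. For quantum $\mathfrak{sl}_2$, Kerler's computations~\cite{Ke1} suggested that the Hennings invariant is $|H_1|$ times the Witten--Reshetikhin--Turaev invariant. This was proved by Chen, Kuppum and Srinivasan~\cite{CKS}, and for the restricted quantum group by Chen, Yu and Zhang~\cite{CYZ}. Kerler~\cite{Ke4} obtained $|H_1|$ itself from an exterior algebra. Berger, Gainutdinov and Runkel~\cite{BGR} found the value $|H_1|^N$ on lens spaces for $N$ pairs of symplectic fermions, and conjectured it for all rational homology spheres. Their conjecture follows from Corollary~\ref{cor_lens} below. We know of no earlier result of this type for general Hopf algebras.

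Other reconstruction theorems start from stronger hypotheses. The papers~\cite{BDSV,Lim} classify TQFTs that extend to circles, while~\cite{Liu,MW} start from a partition function and assume reflection positivity. The theories with $m>0$ vanish on $S^1\times S^2$, which no nonzero TQFT with values in $\kk$-vector spaces does.

\vspace{0.07in}

In Section~\ref{sec_hopf} we realize $\alpha$ by a Hopf algebra in a fusion category. The essential outside inputs are a theorem of Etingof and Penneys~\cite{EP} and Deligne's theorem~\cite{De}. In Section~\ref{sec_split} we show that this Hopf algebra is the tensor product of an exterior algebra and a semisimple Hopf algebra. The first factor contributes $h^m$. Section~\ref{sec_rt} turns the second factor into a Reshetikhin--Turaev invariant, and Section~\ref{sec_examples} collects consequences.

The proof does not express $m$ and $\cM$ in terms of a given non-semisimple category. It also makes no claim about invariants renormalized by modified traces, or about mapping class group representations.

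\section{The Hopf algebra of a theory}\label{sec_hopf}

\subsection{Connected cobordisms and bottom tangles}

An $n$-component \emph{bottom tangle} is a framed oriented tangle of $n$ arcs in a ball. Its endpoints, or \emph{feet}, lie on a line. The feet of the $j$-th arc are in positions $2j-1$ and $2j$, and each arc runs from its right foot to its left foot. Joining the two feet of every arc gives the \emph{closure}.

Let $\Cob$ be the ribbon category of connected cobordisms between once-punctured surfaces, with signature defects~\cite{CY,Ke3,BD}. Its objects are the powers of the punctured torus $H$. A morphism $H^{\otimes r}\to H^{\otimes n}$ is represented by an $n$-component bottom tangle in a handlebody of genus $r$, together with a surgery link, up to Kirby moves that preserve the signature. To compose, one lays the handles of the second handlebody along the arcs of the first tangle. Thus $\End(\one)$ is the monoid of pairs $(M_L,\sigma(L))$, and a bottom tangle $T$ gives a morphism $J(T):\one\to H^{\otimes n}$.

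We write $\psi$ for the braiding. We use the following standard facts, see~\cite{Ke3,Ha,BD}. All the identities among them are isotopies or Kirby moves.

\begin{itemize}
\item[(C1)] $H$ is a Hopf algebra with invertible antipode. The product $\mu$ joins neighboring arcs, the unit $1$ is the trivial arc, $\Delta$ doubles an arc, $\varepsilon$ erases it and $S$ reverses it. The morphism $\lambda:H\to\one$ that closes an arc into a surgery component is a two-sided integral, and $\lambda S=\lambda$.

\item[(C2)] $H$ acts on every object $X$, by dragging all the feet of $X$ along an arc. This action $H\otimes X\to X$ is natural in $X$. It is given by $\varepsilon$ on $\one$, by means of $\Delta$ on tensor products, and by
\[
\ad=\mu(\mu\otimes S)(\id\otimes\psi)(\Delta\otimes\id)
\]
on $H$ itself.

\item[(C3)] Let $v:\one\to H$ be the trivial arc with framing $1$. It is invertible under $\mu$, and $\Delta(v)=(v\otimes v)\cdot c$ defines the clasp $c:\one\to H\otimes H$. The clasp is a nondegenerate Hopf copairing. That is, it makes $H$ self-dual, applying $\varepsilon$ to one leg gives $1$, and applying $\Delta$ to one leg gives two copies of $c$ multiplied on the other leg. Up to inversion, twists and double braidings are the actions of $v$ and $c$. The element $\ell=(\id\otimes\lambda)c$ is a two-sided integral in $H$, with $\lambda(\ell)=1$. It acts on $X$ by encircling it with a $0$-framed surgery component.

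\item[(C4)] Adding an arc that encircles $X$ defines a coaction $X\to X\otimes H$, natural and monoidal in $X$. Up to the antipode, it is obtained by letting the first leg of $c$ act on $X$.

\item[(C5)] Every $J(T)$ is obtained from copies of $1$, $v^{\pm1}$ and $\Delta(v^{\pm1})$ by tensor products, braidings and multiplications~\cite[Sections 5 and 6]{Ha}.

\item[(C6)] Bottom tangles with the same closure differ in the paths that tie the components to the bottom, and a change of paths is effected by $\ad$, see~\cite[Section 11]{Ha}. Hence, after applying a ribbon functor to $\Cob$, any $\ad$-invariant morphisms $t_j:H\to\one$ give an invariant $(t_1\otimes\dots\otimes t_n)J(T)$ of the colored oriented closure. For a suitable choice of $T$, a handle slide is the operation $(\id\otimes\mu)(\Delta\otimes\id)$ on two arcs.
\end{itemize}

We also use two theorems on Hopf algebras in braided rigid categories with split idempotents~\cite{BKLT}. These are the fundamental theorem of Hopf modules, and the existence of a nonzero integral with values in an invertible object.

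\subsection{Two lemmas on ribbon categories}

Call a $\kk$-linear additive ribbon category \emph{moderate} if $\End(\one)=\kk$, its morphism spaces are finite-dimensional, and $\dim\End(X^{\otimes n})$ is bounded by an exponential in $n$ for each $X$. An object is \emph{transparent} if its double braiding with every object is trivial.

\begin{lemma}\label{lem_ss}
A moderate idempotent complete ribbon category with nondegenerate trace pairings $\Hom(X,Y)\times\Hom(Y,X)\to\kk$ is semisimple.
\end{lemma}

\emph{Proof:} Etingof and Penneys~\cite[Corollary 1.5 and Lemma 1.6]{EP} prove that nilpotent endomorphisms in a moderate idempotent complete rigid braided category have trace zero. So the radical of each $\End(X)$ lies in the kernel of the trace pairing, and it vanishes. $\square$

\vspace{0.07in}

Give the category $\sV$ of super vector spaces the trivial twist, so that the odd line $\Pi$ has dimension $-1$. The next lemma is the modularization of Brugui\`eres and M\"uger~\cite{Br,Mu1}, in the generality that we need.

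Let $\cC$ be a moderate semisimple ribbon category with countably many simple objects. Let $\cE$ be a full subcategory of transparent objects with trivial twist, closed under sums, summands, tensor products and duals. Write $X_{\cE}$ for the largest summand of $X$ that lies in $\cE$.

\begin{lemma}\label{lem_deq}
There are a moderate semisimple ribbon category $\cC_{\cE}$ and a ribbon functor $F:\cC\boxtimes\sV\to\cC_{\cE}$ such that:
\begin{enumerate}
\item Every object is a summand of some $F(X)$.
\item For $X\in\cC$, the sum of all copies of $\one$ and $\Pi$ in $F(X)$ is $F(X_{\cE})$.
\item Every morphism $F(X)\to F(Y)$ has the form $(\id\otimes u)F(f)$, with $f:X\to Y\otimes E$, $E\in\cE\boxtimes\sV$ and $u:F(E)\to\one$.
\end{enumerate}
\end{lemma}

\emph{Proof:} The category $\cE$ is symmetric, and the lengths of tensor powers in it grow at most exponentially. By Deligne's theorem~\cite{De} it has a symmetric fiber functor $\omega$ to $\sV$. (The theorem is stated for finitely generated categories. Uniqueness of the fiber functor lets one pass to a countable union.) Extend $\omega$ to $\cE\boxtimes\sV$ by the identity on $\sV$.

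The regular algebra $\cO=\bigoplus_{E\in\Irr\cE}E\otimes\omega(E)^*$ is a commutative, transparent ind-object of $\cC\boxtimes\sV$ with trivial twist. Let $\cC_{\cE}$ be the idempotent completion of the ribbon category of free $\cO$-modules $F(X)=X\otimes\cO$. Then $F(E)\cong\omega(E)$ for $E\in\cE$. For $X\in\cC$, the spaces $\Hom(\one,F(X))$ and $\Hom(\Pi,F(X))$ are the even and odd parts of $\omega(X_{\cE})$. This gives (1)--(3), the equality $\End(\one)=\kk$, and nondegeneracy of the trace pairings.

It remains to bound the total dimension $d_n$ of $\omega(E_n)$, where $E_n=((X\otimes X^*)^{\otimes n})_{\cE}$. Since $E_n^{\otimes k}$ is a summand of $(X\otimes X^*)^{\otimes nk}$, we have $\dim\End(E_n^{\otimes k})\le C^{nk}$. This algebra contains the image of the group algebra of $S_k$. By Schur--Weyl duality for $\omega(E_n)$, the dimension of that image is at least $d_n^k$ divided by a polynomial in $k$. Letting $k$ grow gives $d_n\le C^n$. So $\cC_{\cE}$ is moderate, and Lemma~\ref{lem_ss} applies. $\square$

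\vspace{0.07in}

Simple objects of a semisimple ribbon category have nonzero dimension. So $X$ and $\Pi\otimes X$ are never isomorphic for a simple $X\in\cC_{\cE}$. We write $\Irr/\Pi$ for a set of representatives of these pairs that contains $\one$.

\subsection{From a theory to a fusion category}

Let $\alpha$ be a multiplicative invariant of exponential growth. Linearize $\Cob$, replace each closed $(M_L,\sigma(L))$ by the scalar $\alpha(L)$, divide by the kernels of the trace pairings, and add direct sums and summands. Call the result $\cC$. It is the analogue of the categories attached to two-dimensional theories in~\cite{KS,KOK}.

Morphisms $H^{\otimes g}\to\one$ in $\Cob$ are represented by links in $V$. Morphisms $\one\to H^{\otimes g}$ are represented by links in the exterior $V'$ of the trivial bottom tangle. Hence
\[
\dim\Hom_{\cC}(\one,H^{\otimes g})=\dim\alpha(\Sigma_g).
\]
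As $H$ is self-dual, $\cC$ is moderate. It is semisimple by Lemma~\ref{lem_ss}.

Let $\cE\subset\cC$ consist of the objects on which $H$ acts through $\varepsilon$. By (C2) and (C3) it satisfies the assumptions of Lemma~\ref{lem_deq}. Put
\[
\cD=\cC_{\cE},
\]
and keep the names $H,v,c,\lambda,\ell$ for the images in $\cD$. The closure $L$ of a bottom tangle $T$ satisfies $\alpha(L)=\lambda^{\otimes n}J(T)$ in $\cD$.

Let $H$ act trivially on $\Pi$. By Lemma~\ref{lem_deq}(3), the action (C2) is natural for all morphisms of $\cD$, and so it extends to all objects of $\cD$. The same holds for the coaction (C4). In particular, every morphism $H\to\one$ in $\cD$ is $\ad$-invariant.

The invariants of the action on $X$ are the kernel of a morphism $X\to H^*\otimes X$, so $F$ preserves them. They agree with the invariants of the coaction, since $c$ is nondegenerate. Lemma~\ref{lem_deq}(2) now gives:
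\begin{equation}\label{eq_inv}
\text{the invariants of $X\in\cD$ are the sum of all copies of $\one$ and $\Pi$ in $X$.}
\end{equation}

The coaction on $X$ gives a coefficient map $X^*\otimes X\to H$ and a character $\chi_X:\one\to H$. They satisfy $\chi_X\chi_Y=\chi_{X\otimes Y}$ and $\varepsilon(\chi_X)=\dim X$. Let $K\subset H$ be the sum of the images of all coefficient maps. It is a Hopf subalgebra, because the coaction is natural and monoidal.

\begin{prop}\label{prop_K}
The category $\cD$ is fusion. The Hopf algebra $K$ has two-sided integrals $\lambda_K:K\to\one$ and $e:\one\to K$ with
\[
\lambda_K(1)=1,\qquad \varepsilon(e)=1,\qquad \lambda_K(e)\ne0.
\]
\end{prop}

\emph{Proof:} Take a nonzero right integral $\lambda_K:K\to I$, with $I$ invertible. The coaction on $X$ followed by $\lambda_K$ lands in the invariants of $X$, tensored with $I$. By~(\ref{eq_inv}), $\lambda_K$ kills the coefficients of every simple object other than $\one$ and $\Pi$. The coefficients of those two objects are multiples of $1$. So $I=\one$, we can normalize $\lambda_K(1)=1$, and $\lambda_K$ is two-sided. Moreover,
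\[
\lambda_K(\chi_X\chi_{Y^*})=\dim\Hom(Y,X)-\dim\Hom(\Pi\otimes Y,X).
\]
Thus the characters $\chi_X$, $X\in\Irr/\Pi$, are linearly independent in the finite-dimensional space $\Hom(\one,H)$. Hence $\cD$ is fusion.

The number $d=\sum_{X\in\Irr/\Pi}\dim(X)^2$ is half of the global dimension of $\cD$. It is nonzero by~\cite[Theorem 2.3]{ENO}. Put
\[
e=d^{-1}\sum_{X\in\Irr/\Pi}\dim(X)\chi_X.
\]
The coefficient maps give a surjective Hopf algebra map from the coend of $\cD$ onto $K$. The color $\Omega$ is a two-sided integral in that coend~\cite{Ke1,Vi}, and its image is $2de$. So $e$ is a two-sided integral in $K$, with $\varepsilon(e)=1$ and $\lambda_K(e)=d^{-1}$. $\square$

\section{Splitting off an exterior algebra}\label{sec_split}

We keep the notation of the last section. Let $\mathfrak{z}\subset H$ be the sum of all copies of $\one$ and $\Pi$, regarded as a super vector space. The adjoint action on $\mathfrak{z}$ is trivial, so $\mu=\mu\psi$ on $H\otimes\mathfrak{z}$. Thus $\mathfrak{z}$ is a central supercommutative subalgebra. It is transparent, so calculations with its elements follow the usual sign rule. A superscript $+$ will denote an augmentation ideal.

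\subsection{The part that acts trivially}

The integral $e$ is a central idempotent of $H$. Since $K^+e=0$ and $1-e\in K^+$, we have $K^+H=(1-e)H$. This is a Hopf ideal. Consider the quotient Hopf algebra
\[
\pi:H\lra P=H/K^+H\cong eH.
\]
The tensor $(\id\otimes\pi)c$ embeds $P^*$ into $H$. Its image $Z$ is a Hopf subalgebra, and this tensor puts $Z$ and $P$ in Hopf duality.

\begin{prop}\label{prop_Z}
$Z\subset\mathfrak{z}$. There are a finite abelian group $\Gamma$ and a purely odd space $W$ of primitive elements such that
\[
Z=\kk[\Gamma]\otimes\textstyle\bigwedge W,\qquad P\cong\kk^{\Gamma}\otimes\bigwedge W^*.
\]
\end{prop}

\emph{Proof:} The coaction on any $X$ lands in $X\otimes K$, and $\pi|_K=\varepsilon$. By (C4), $Z$ acts on every object through $\varepsilon$. In particular, it acts trivially on $H$. In any braided Hopf algebra,
\begin{equation}\label{eq_ad}
\mu=\mu(\ad\otimes\id)(\id\otimes\psi)(\Delta\otimes\id).
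\end{equation}
As $Z$ is a subcoalgebra, we obtain
\[
\mu=\mu\,\psi_{Z,H}\quad\text{on }Z\otimes H.
\]
Apply $S$, and use $S\mu=\mu\psi(S\otimes S)$ together with $S(Z)=Z$. This gives $\mu\psi_{Z,H}=\mu\psi_{H,Z}\psi_{Z,H}$, that is,
\[
\mu=\mu\,\psi_{H,Z}\quad\text{on }H\otimes Z.
\]
Substituting into the definition of $\ad$, we find that on $H\otimes Z$
\[
\ad=\mu(\id\otimes\mu)(\id\otimes S\otimes\id)(\Delta\otimes\id)=\varepsilon\otimes\id.
\]
So $H$ acts trivially on $Z$, and $Z\subset\mathfrak{z}$ by~(\ref{eq_inv}).

The dual object $P\cong eH$ is then also a sum of copies of $\one$ and $\Pi$, so $eH\subset\mathfrak{z}$. Hence $Z$ and its dual $P$ are both supercommutative. A finite-dimensional supercommutative and supercocommutative Hopf superalgebra over $\kk$ has the stated form, by the Cartier--Kostant theorem~\cite{Ko}. $\square$

\begin{lemma}\label{lem_W}
The map $\pi$ is injective on $W$.
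\end{lemma}

\emph{Proof:} Let $w\in W$ satisfy $ew=0$. Applying $\Delta$ gives
\[
\Delta(e)(1\otimes w)=-\Delta(e)(w\otimes1).
\]
Extend $\lambda_K$ to a morphism $H\to\one$, using semisimplicity of $\cD$, and apply it to the first leg. The left side becomes $\lambda_K(e)w$. The right side becomes an element of $K$, because $\Delta(e)\in K\otimes K$. As $\lambda_K(e)\neq0$, we get $w\in K$. Now
\[
\lambda_K(w)1=(\id\otimes\lambda_K)\Delta(w)=w+\lambda_K(w)1,
\]
so $w=0$. $\square$

\subsection{Factorization of the Hopf algebra}

Put $N=\bigwedge W$, a central Hopf subalgebra of $H$. The following splitting is a Hopf algebra analogue of M\"uger's theorem that a nondegenerate subcategory of a braided fusion category is a direct factor~\cite{Mu2}.

The inclusion $N\subset Z$ is dual to a projection $P\to N^*$, which is bijective on primitive elements. By Lemma~\ref{lem_W}, the composition $N\to H\to P\to N^*$ is an isomorphism. We use it to identify $N^*$ with $N$, and obtain a Hopf algebra projection
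\[
p:H\lra N,\qquad p|_N=\id.
\]
By construction,
\begin{equation}\label{eq_cN}
c_N=(\id\otimes p)c\ \text{ lies in $N\otimes N$ and is nondegenerate there.}
\end{equation}
Let $p':H\to H'=H/N^+H$ be the quotient Hopf algebra.

\begin{prop}\label{prop_split}
The map $\Phi=(p\otimes p')\Delta:H\to N\otimes H'$ is an isomorphism of Hopf algebras, and $\Phi(v)=p(v)\otimes p'(v)$.
\end{prop}

\emph{Proof:} $\Phi$ is an algebra map. Multiplication by $N$ and the coaction $(p\otimes\id)\Delta$ make $H$ a Hopf module over $N$. So $\Phi$ is bijective, by the fundamental theorem of Hopf modules.

By~(\ref{eq_cN}), $p$ is the transpose of the inclusion $N\subset H$ with respect to the nondegenerate Hopf copairing $c$. Since $N$ is central and transparent, $p$ is cocentral:
\[
(p\otimes\id)\Delta=\psi(\id\otimes p)\Delta.
\]
Therefore $\Phi$ is also a coalgebra map.

Finally, $p'|_N=\varepsilon$, so~(\ref{eq_cN}) gives $(p'\otimes p)c=1\otimes1$. By (C3), $(p'\otimes p)\Delta(v)=p'(v)\otimes p(v)$. Cocentrality turns this into the formula for $\Phi(v)$. $\square$

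\vspace{0.07in}

The element $p(v)$ is even with counit $1$, so $p(v)=\exp(\nu)$ for an even element $\nu\in N^+$. By (C3),
\[
c_N=\exp(\Delta\nu-\nu\otimes1-1\otimes\nu).
\]
As $c_N$ is a Hopf copairing, its logarithm is primitive in each leg, and so it lies in $W\otimes W$. Hence $\nu\in\bigwedge^2W$. This form is nondegenerate because $c_N$ is. Therefore $\dim W=2m$ is even, and in a suitable basis of $W$
\[
\nu=\sum_{s=1}^m\xi_s\eta_s .
\]
Let $\ell_N=\nu^m/m!$, and let $\lambda_N:N\to\one$ be the Berezin integral with $\lambda_N(\ell_N)=1$.

Identify $H$ with $N\otimes H'$ through $\Phi$. The integral $\lambda$ is a map of $N$-comodules to the trivial comodule, so
\[
\lambda=\lambda_N\otimes\lambda'
\]
for a unique $\lambda':H'\to\one$. Restricting to $\ell_N\otimes H'$ shows that $\lambda'$ is a two-sided integral of $H'$. Also $\lambda'S=\lambda'$, since $S(\ell_N)=\ell_N$. From the formula for $\Phi(v)$ we get $c=c_N\otimes c'$, where $c'=(p'\otimes p')c$.

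\begin{lemma}\label{lem_norm}
$\lambda'(1)\ne0$.
\end{lemma}

\emph{Proof:} Let $e_0\in eH\cong\kk^\Gamma\otimes N^*$ be the idempotent supported at the identity of $\Gamma$. Then $\varepsilon(e_0)=1$, and $p$ maps $e_0H$ isomorphically onto $N$. So $e_0H=e_0N$.

The integral $\ell$ is nonzero, lies in $e_0H$, and is killed by $N^+$. Hence $\ell=s\,e_0\ell_N$ with $s\ne0$, and $\Phi(\ell)=s\,\ell_N\otimes p'(e_0)$. On the other hand,
\[
\Phi(\ell)=(\id\otimes\lambda_N)c_N\otimes(\id\otimes\lambda')c'.
\]
Apply $\varepsilon$ to the factor $H'$. The first expression gives $s\,\ell_N\neq 0$, and the second gives a multiple of $\lambda'(1)$. $\square$

\subsection{Factorization of the invariant}

\begin{prop}\label{prop_factor}
$\alpha=h^m\tau$, where $\tau$ is a multiplicative invariant of exponential growth with $\tau(U_0)\ne0$.
\end{prop}

\emph{Proof:} Let $T$ be an $n$-component bottom tangle with closure $L$. Since $N$ is transparent, $\Phi$ identifies $H^{\otimes n}$ with $N^{\otimes n}\otimes H'^{\otimes n}$, compatibly with braidings and multiplications. We claim that
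\[
J(T)=J_N(T)\otimes J'(T),\qquad J_N(T)=\exp\Big(\sum_{j,k=1}^n(A_L)_{jk}\sum_{s=1}^m\xi_s^{(j)}\eta_s^{(k)}\Big).
\]
Here $J'(T)=p'^{\otimes n}J(T)$, and superscripts number the tensor factors.

By Proposition~\ref{prop_split}, the claim holds for $1$, $v^{\pm1}$ and $\Delta(v^{\pm1})$. It is preserved by tensor products and braidings. It is also preserved by multiplication, which adds two rows and the corresponding two columns of the linking matrix. So it follows from (C5).

Now $\lambda_N^{\otimes n}J_N(T)$ is a product of $m$ Gaussian Berezin integrals, each equal to $\det A_L$. Thus $\alpha=h^m\tau$, where
\[
\tau(L)=(\sqrt{-1})^{-mn}\,(\lambda'p')^{\otimes n}J(T).
\]
By (C6), $\tau$ depends only on $L$. Orientations do not matter because $\lambda'S=\lambda'$. Handle slides do not change $\tau$, because $p'$ is a Hopf algebra map and $\lambda'$ is an integral. Clearly $\tau$ is multiplicative under $\sqcup$. We have $\tau(U_1)\tau(U_{-1})=1$, as this holds for $\alpha$ and $h$. Lemma~\ref{lem_norm} says that $\tau(U_0)\ne0$.

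Finally, color all components of a link in $V$ or $V'$ by $\lambda'p'$. This gives a morphism $H^{\otimes g}\to\one$ or $\one\to H^{\otimes g}$ in $\cD$, and the pairing defined by $\tau$ factors through their composition. Hence
\[
\dim\tau(\Sigma_g)\le\dim\Hom_{\cD}(\one,H^{\otimes g})\le\FP(H)^g,
\]
where $\FP$ is the Frobenius--Perron dimension. $\square$

\section{Theories that do not vanish on \texorpdfstring{$S^1\times S^2$}{S1 x S2}}\label{sec_rt}

In this section $\alpha$ is a multiplicative invariant of exponential growth with
\[
\delta=\alpha(U_0)\ne0.
\]
We show that $\alpha=\tau_{\cM}$ for some $\cM$. The category $\cD$ itself is too small to serve as $\cM$. For instance, it is $\sV$ for an abelian Chern--Simons theory. So we first extract a colored link invariant from $\cD$, and then apply the universal construction a second time.

\subsection{Colored links}

We have $\varepsilon(\ell)=\lambda(1)=\delta$. So $\delta^{-1}(\id\otimes S)\Delta(\ell)$ is a separability idempotent for $H$. Every left ideal is a summand of $H$ in $\cD$, hence a summand as a module, and hence is generated by an idempotent in $\Hom(\one,H)$. It follows that the central algebra $\mathfrak{z}$ has no nonzero nilpotent elements. In particular it has no odd part, and it has a basis of orthogonal idempotents $e_j$, $j\in I$.

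Put $\lambda_j=\lambda(e_j\,\cdot):H\to\one$. The Frobenius form $\lambda\mu$ is nondegenerate on $\mathfrak{z}$, so $\lambda(e_j)\ne0$. Choose square roots $r_j$ and define $t_j$ by
\[
r_j^2=\lambda(e_j)/\delta,\qquad t_j=\lambda_j/r_j .
\]
By (C6), the morphisms $t_j$ give an invariant $\langle L\rangle$ of oriented framed links with components colored by $I$. We extend it multilinearly in the colors. The color $\Omega_0=\sum_j r_jt_j$ equals $\lambda$. So $\alpha(L)$ is $\langle L\rangle$ with all components colored by $\Omega_0$. Moreover, any strand can be slid over a component colored by $\Omega_0$.

The next lemma is a version of the encirclement relation of skein theory~\cite{Li}.

\begin{lemma}\label{lem_saddle}
Suppose that a ball meets a colored link in two parallel strands of the same color $j$ and opposite orientations. Let $L^\circ$ be obtained by encircling the two strands with a $0$-framed circle colored $\Omega_0$. Let $L^\asymp$ be obtained by replacing the two strands with a cap and a cup. Then
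\[
\langle L^\circ\rangle=r_j^{-1}\langle L^\asymp\rangle.
\]
\end{lemma}

\emph{Proof:} Suppose first that the strands lie on different components. Present the link by a bottom tangle in which the strands are the adjacent feet of two neighboring arcs. Passing to $L^\asymp$ is then $\mu$. Let $E:H\otimes H\to H\otimes H$ be the encircling of these two feet.

In $\Cob$ we have $(\lambda\otimes\id)E=\mu$. Indeed, slide the second arc over the closed first arc to free it from the circle. The circle becomes a $0$-framed meridian of the closed arc, and this pair of surgery components cancels. The morphism $E$ commutes with multiplication by $e_j$ on either arc. So $(\lambda_j\otimes\lambda_j)E=\lambda_j\mu$, which says that $(t_j\otimes t_j)E=r_j^{-1}t_j\mu$.

Suppose next that the strands lie on one component. Present $L^\asymp$ by a bottom tangle in which the two new components are neighboring arcs. Then $L^\circ$ is obtained by letting $\ell$ act on the second arc and applying $\mu$.

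The element $\ell/\delta$ acts as the natural projection onto invariants. By~(\ref{eq_inv}), on $H$ this projection is $\sum_k e_k\lambda_k/\lambda(e_k)$. Therefore
\[
t_j\,\mu\big(\id\otimes\ad(\ell\otimes\id)\big)=\frac{\delta}{r_j\lambda(e_j)}\,\lambda_j\otimes\lambda_j=r_j^{-1}\,t_j\otimes t_j. \qquad\square
\]

\subsection{The category of colored tangles}

Linearize the ribbon category of oriented framed tangles colored by $I$, and evaluate closed links by $\langle\ \rangle$. Divide by the kernels of the trace pairings, and add direct sums and summands. Call the result $\cT$, and let $X_j$ be the positive point of color $j$.

\begin{prop}\label{prop_T}
$\cT$ is moderate and semisimple.
\end{prop}

\emph{Proof:} Let $Y$ be a word in the $X_j$ and $X_j^*$ with $\Hom(\one,Y)\ne0$. After a braiding we may assume that
\[
Y=(X_{j_1}\otimes X_{j_1}^*)\otimes\dots\otimes(X_{j_n}\otimes X_{j_n}^*).
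\]
Take any tangle from $\one$ to $Y$. The two strands ending on the $k$-th pair of points have the same color and opposite orientations. Read Lemma~\ref{lem_saddle} from right to left, with these strands as the cap and the cup. It replaces our tangle by a linear combination of tangles in which the $k$-th pair is joined by a short arc.

Doing this for all $k$, we see that $\Hom(\one,Y)$ is spanned by $n$-component bottom tangles with additional closed colored components. Each of these defines an element of $\Hom_{\cD}(\one,H^{\otimes n})$. Closing it up by a fixed colored tangle is a linear functional on that space. So
\[
\dim\Hom_{\cT}(\one,Y)\le\FP(H)^n .
\]
Hence $\cT$ is moderate, and Lemma~\ref{lem_ss} applies. $\square$

\vspace{0.07in}

Let $\cE'\subset\cT$ be the subcategory of all transparent objects. The usual sliding arguments give two facts.

First, a $0$-framed circle colored $\Omega_0$ acts on a simple object $Y$ by a scalar. Sliding another strand over the circle changes a crossing of that strand with $Y$. So the scalar vanishes unless $Y$ is transparent, and then it equals $\delta$.

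Second, sliding $Y$ over a distant $U_1$ colored $\Omega_0$ twists $Y$ and links it with the circle. For transparent $Y$ the circle can be pulled off again. Since $\alpha(U_1)\ne0$, the twist on $\cE'$ is trivial.

We can therefore apply Lemma~\ref{lem_deq} and set
\[
\cM=\cT_{\cE'} .
\]

\begin{prop}\label{prop_rt}
$\cM$ is a ribbon fusion category whose transparent simple objects are $\one$ and $\Pi$, and $\alpha=\tau_{\cM}$.
\end{prop}

\emph{Proof:} Sliding over $\Omega_0$ is an identity between tangles in $\cT$, so it is preserved by $F$. Inserting idempotents of $\cM$, we see that it holds for strands colored by arbitrary objects of $\cM$.

By the first fact above and Lemma~\ref{lem_deq}(2), a $0$-framed circle colored $\Omega_0$ acts on any object of $\cM$ as $\delta$ times the projection onto the copies of $\one$ and $\Pi$. On a transparent object it acts by $\delta$. So $\one$ and $\Pi$ are the only transparent simple objects.

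Write $\Omega_0=\sum_U a_UU$, a finite combination of simple objects of $\cM$. Let $s(U,Y)$ be the value of the Hopf link colored by $U$ and $Y$. Encircle $Y\otimes Y'^*$ by $\Omega_0$ and take the trace. For $Y,Y'\in\Irr/\Pi$ we get
\[
\sum_U \frac{a_U}{\dim U}\,s(U,Y)\,s(U,Y'^*)=\begin{cases}\delta,& Y=Y',\\ 0,& Y\ne Y'.\end{cases}
\]
So the vectors $(s(U,Y))_U$, $Y\in\Irr/\Pi$, are linearly independent in a finite-dimensional space. Hence $\cM$ is fusion. Its global dimension $\dim\cM$ is nonzero~\cite[Theorem 2.3]{ENO}.

Strands can be slid over the color $\Omega$ of $\cM$ as well. Replace one component of a colored link by two parallel copies, colored $\Omega$ and $\Omega_0$. Sliding either copy over the other turns it into a distant $0$-framed unknot. Comparing the two results shows that $\dim\cM\cdot\Omega_0$ and $\delta\cdot\Omega$ give the same values as colors. Therefore
\[
\alpha(L)=D^{-|L|}F_{\cM}(L),\qquad D=\dim\cM/\delta.
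\]
The equation $\alpha(U_1)\alpha(U_{-1})=1$ says that $D^2$ is the product of the Gauss sums. $\square$

\vspace{0.07in}

Apply Proposition~\ref{prop_rt} to the invariant $\tau$ of Proposition~\ref{prop_factor}. This proves the implication (1)$\Rightarrow$(2) of Theorem~\ref{thm_main}, with $\cM$ as described there. Since $h(U_0)=0$ and $\tau(U_0)\neq 0$, we have $m=0$ exactly when $\alpha(U_0)\ne0$.

\section{Examples and consequences}\label{sec_examples}

\subsection{Hennings and Lyubashenko invariants}

Let $\mathcal{A}$ be a finite unimodular ribbon category, and let $H_{\mathcal{A}}$ be its end $\int_X X\otimes X^*$. The Lyubashenko invariant colors all components by the integral $H_{\mathcal{A}}\to\one$. The Hennings invariant is the case of modules over a Hopf algebra, and $\tau_{\cM}$ is the semisimple case~\cite{Ke1,Vi}.

Links in $V$ and $V'$ give morphisms $H_{\mathcal{A}}^{\otimes g}\to\one$ and $\one\to H_{\mathcal{A}}^{\otimes g}$, and the pairing is their composition~\cite{Ha,BD}. So the state space has dimension at most
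\[
\dim\Hom_{\mathcal{A}}(\one,H_{\mathcal{A}}^{\otimes g})\le\FP(H_{\mathcal{A}})^g .
\]
Thus all these invariants have exponential growth. By Maschke's theorem, the value on $U_0$ is nonzero exactly when $\mathcal{A}$ is semisimple~\cite{Ke2}. This proves Theorem~\ref{thm_hennings}.

The invariant $h$ has exponential growth too. For $L\subset V$ and $L'\subset V'$, the off-diagonal block of $A_{L\cup L'}$ is $BB'^{\,t}$. Here $B$ and $B'$ have $g$ columns and record the homology classes of the components. Write $\det A_{L\cup L'}$ as a Berezin integral. The terms that mix $L$ and $L'$ involve only $2g$ odd linear forms from each side. Expanding them gives $\dim h(\Sigma_g)\le4^g$.

The rank of an entrywise product of matrices is at most the product of the ranks. So $h^m\tau_{\cM}$ has exponential growth, which is the implication (2)$\Rightarrow$(1) of Theorem~\ref{thm_main}.

\subsection{The generating function of lens spaces}

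Twists in a ribbon fusion category are roots of unity, by Vafa's theorem~\cite{EGNO}. So $\tau_{\cM}(U_p)$ is periodic in $p\in\mathbb{Z}$, and it is nonzero at $p=1$. Since $h(U_p)=\sqrt{-1}\,p$, we obtain the following description of $m$. It proves that $m$ is unique and completes the proof of Theorem~\ref{thm_main}.

\begin{corollary}
For a multiplicative invariant of exponential growth, the series
\[
Z_\alpha(T)=\sum_{p\ge0}\alpha(U_p)T^p
\]
is a rational function. Its poles are roots of unity, and each of them has order exactly $m+1$.
\end{corollary}

In one case the lens spaces determine the whole invariant.

\begin{corollary}\label{cor_lens}
Let $\alpha$ be a multiplicative invariant of exponential growth, and let $N\ge1$. If $\oa(M_{U_p})=p^N$ for all $p>0$, then $\oa(M)=|H_1(M)|^N$ for all $M$.
\end{corollary}

\emph{Proof:} Write $\alpha=h^m\tau_{\cM}$, with $\cM$ as in Proposition~\ref{prop_rt}. Then $m=N$, and $\tau_{\cM}(U_p)$ is constant for $p>0$. By periodicity it is constant for all $p$. So $\tau_{\cM}(U_0)^2=\tau_{\cM}(U_1)\tau_{\cM}(U_{-1})=1$, that is, $D^2=(\dim\cM)^2$.

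The $0$-framed Hopf link presents $S^3$ with signature zero, so $F_{\cM}$ takes the value $D^2$ on it. By encirclement this value is $2\dim\cM$. Hence $\dim\cM=2$.

The numbers $\dim(X)^2$ are totally positive algebraic numbers~\cite[Theorem 2.3]{ENO}. So $\one$ and $\Pi$ are the only simple objects, and $\tau_{\cM}(L)=(\pm1)^{|L|}$. Thus $\overline{\tau}_{\cM}=1$ on rational homology spheres. On other manifolds both sides of the claim vanish. $\square$

\vspace{0.07in}

Together with the lens space computation of~\cite{BGR}, this shows that the Lyubashenko invariant of $N$ pairs of symplectic fermions is $|H_1|^N$, as conjectured there.

\subsection{Rigidity}

There are countably many ribbon fusion categories up to equivalence, and each is defined over a number field, by Ocneanu rigidity~\cite{ENO}.

\begin{corollary}\label{cor_count}
There are only countably many multiplicative invariants of exponential growth, and each takes its values in a number field. This applies to all Hennings and Lyubashenko invariants, although the underlying Hopf algebras can have continuous moduli.
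\end{corollary}

\emph{Remark:} In contrast with dimension two, finite-dimensionality of the state spaces is not enough for Theorem~\ref{thm_main}. Take
\[
\alpha(L)=t^{\dim H_1(M_L;\mathbb{F}_2)},\qquad t\in\kk^*.
\]
Up to a scalar, the vector of a 3-manifold with boundary $\Sigma_g$ depends only on the Lagrangian that the manifold determines in $H_1(\Sigma_g;\mathbb{F}_2)$. This follows from the Mayer--Vietoris sequence. So all state spaces are finite-dimensional. For transcendental $t$, the value $\alpha(U_2)=t$ is not algebraic, and the growth is faster than exponential by Corollary~\ref{cor_count}.

\subsection{Invariants that are not multiplicative}

Let $\alpha$ be any invariant of exponential growth. Distant union makes the state space $R=\alpha(S^2)$ a finite-dimensional commutative algebra, and each character of $R$ is a multiplicative invariant. The pairing on $R$ is nondegenerate. So such a character is a finite linear combination of the invariants $L\mapsto\alpha(L\sqcup L_0)$, and it has exponential growth. If $R$ is reduced, $\alpha$ is a linear combination of these characters.

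\begin{corollary}
An invariant of exponential growth whose algebra $\alpha(S^2)$ is reduced is a finite sum
\[
\alpha=\sum_j b_j\,h^{m_j}\tau_{\cM_j},\qquad b_j\in\kk.
\]
\end{corollary}

In dimension two, a reduced algebra of the circle gives a decomposition of the generating function into terms $b_j/(1-\gamma_jT)$. The corollary is the three-dimensional form of that decomposition. We leave open the case where $\alpha(S^2)$ has nilpotent elements, which is the counterpart of multiple poles.

\begin{thebibliography}{BHMV}
\raggedright

\bibitem[BDSV]{BDSV} B.~Bartlett, C.~Douglas, C.~Schommer-Pries and J.~Vicary, {\sl Modular categories as representations of the 3-dimensional bordism 2-category}, arXiv:1509.06811.

\bibitem[BD]{BD} A.~Beliakova and M.~De Renzi, {\sl Kerler--Lyubashenko functors on 4-dimensional 2-handlebodies}, arXiv:2105.02789.

\bibitem[BGR]{BGR} J.~Berger, A.~M.~Gainutdinov and I.~Runkel, {\sl Non-semisimple link and manifold invariants for symplectic fermions}, preprint, 2023.

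\bibitem[BKLT]{BKLT} Yu.~Bespalov, T.~Kerler, V.~Lyubashenko and V.~Turaev, {\sl Integrals for braided Hopf algebras}, J. Pure Appl. Algebra {\bf 148} (2000), 113--164.

\bibitem[BHMV]{BHMV} C.~Blanchet, N.~Habegger, G.~Masbaum and P.~Vogel, {\sl Topological quantum field theories derived from the Kauffman bracket}, Topology {\bf 34} (1995), 883--927.

\bibitem[Br]{Br} A.~Brugui\`eres, {\sl Cat\'egories pr\'emodulaires, modularisations et invariants des vari\'et\'es de dimension 3}, Math. Ann. {\bf 316} (2000), 215--236.

\bibitem[CKS]{CKS} Q.~Chen, S.~Kuppum and P.~Srinivasan, {\sl On the relation between the WRT invariant and the Hennings invariant}, Math. Proc. Cambridge Philos. Soc. {\bf 146} (2009), 151--163.

\bibitem[CYZ]{CYZ} Q.~Chen, C.-C.~Yu and Y.~Zhang, {\sl Three-manifold invariants associated with restricted quantum groups}, Math. Z. {\bf 272} (2012), 987--999.

\bibitem[CY]{CY} L.~Crane and D.~Yetter, {\sl On algebraic structures implicit in topological quantum field theories}, J. Knot Theory Ramif. {\bf 8} (1999), 125--163.

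\bibitem[De]{De} P.~Deligne, {\sl Cat\'egories tensorielles}, Moscow Math. J. {\bf 2} (2002), 227--248.

\bibitem[EGNO]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik, {\sl Tensor categories}, Math. Surveys Monogr. {\bf 205}, AMS, 2015.

\bibitem[ENO]{ENO} P.~Etingof, D.~Nikshych and V.~Ostrik, {\sl On fusion categories}, Ann. of Math. {\bf 162} (2005), 581--642.

\bibitem[EP]{EP} P.~Etingof and D.~Penneys, {\sl Rigidity of non-negligible objects of moderate growth in braided categories}, arXiv:2412.17681.

\bibitem[Ha]{Ha} K.~Habiro, {\sl Bottom tangles and universal invariants}, Alg. Geom. Top. {\bf 6} (2006), 1113--1214.

\bibitem[He]{He} M.~Hennings, {\sl Invariants of links and 3-manifolds obtained from Hopf algebras}, J. London Math. Soc. {\bf 54} (1996), 594--624.

\bibitem[Ke1]{Ke1} T.~Kerler, {\sl Genealogy of non-perturbative quantum-invariants of 3-manifolds: the surgical family}, in Geometry and Physics, Lect. Notes Pure Appl. Math. {\bf 184}, Dekker, 1997, 503--547.

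\bibitem[Ke2]{Ke2} T.~Kerler, {\sl On the connectivity of cobordisms and half-projective TQFT's}, Comm. Math. Phys. {\bf 198} (1998), 535--590.

\bibitem[Ke3]{Ke3} T.~Kerler, {\sl Towards an algebraic characterization of 3-dimensional cobordisms}, Contemp. Math. {\bf 318} (2003), 141--173.

\bibitem[Ke4]{Ke4} T.~Kerler, {\sl Homology TQFT's and the Alexander--Reidemeister invariant of 3-manifolds via Hopf algebras and skein theory}, Canad. J. Math. {\bf 55} (2003), 766--821.

\bibitem[Kh]{Kh} M.~Khovanov, {\sl Universal construction of topological theories in two dimensions}, arXiv:2007.03361.

\bibitem[KOK]{KOK} M.~Khovanov, V.~Ostrik and Y.~Kononov, {\sl Two-dimensional topological theories, rational functions and their tensor envelopes}, Selecta Math. {\bf 28} (2022).

\bibitem[KS]{KS} M.~Khovanov and R.~Sazdanovic, {\sl Bilinear pairings on two-dimensional cobordisms and generalizations of the Deligne category}, arXiv:2007.11640.

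\bibitem[Ki]{Ki} R.~Kirby, {\sl A calculus for framed links in $S^3$}, Invent. Math. {\bf 45} (1978), 35--56.

\bibitem[Ko]{Ko} B.~Kostant, {\sl Graded manifolds, graded Lie theory, and prequantization}, Lect. Notes in Math. {\bf 570}, Springer, 1977, 177--306.

\bibitem[Li]{Li} W.~B.~R.~Lickorish, {\sl The skein method for three-manifold invariants}, J. Knot Theory Ramif. {\bf 2} (1993), 171--194.

\bibitem[Lim]{Lim} G.~Lim, {\sl All once-extended 3D TQFTs are Reshetikhin--Turaev theories}, arXiv:2608.26068.

\bibitem[Liu]{Liu} Z.~Liu, {\sl Functional integral construction of topological quantum field theory}, preprint, 2024.

\bibitem[Ly]{Ly} V.~Lyubashenko, {\sl Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity}, Comm. Math. Phys. {\bf 172} (1995), 467--516.

\bibitem[MW]{MW} J.~McNamara and Z.~Wang, {\sl Wormholes as red herrings: reflection positivity and the reconstruction of unitary quantum field theories}, arXiv:2607.01322.

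\bibitem[Mu1]{Mu1} M.~M\"uger, {\sl Galois theory for braided tensor categories and the modular closure}, Adv. Math. {\bf 150} (2000), 151--201.

\bibitem[Mu2]{Mu2} M.~M\"uger, {\sl On the structure of modular categories}, Proc. London Math. Soc. {\bf 87} (2003), 291--308.

\bibitem[Oh]{Oh} T.~Ohtsuki, {\sl Invariants of 3-manifolds derived from universal invariants of framed links}, Math. Proc. Cambridge Philos. Soc. {\bf 117} (1995), 259--273.

\bibitem[RT]{RT} N.~Reshetikhin and V.~Turaev, {\sl Invariants of 3-manifolds via link polynomials and quantum groups}, Invent. Math. {\bf 103} (1991), 547--597.

\bibitem[Vi]{Vi} A.~Virelizier, {\sl Kirby elements and quantum invariants}, Proc. London Math. Soc. {\bf 93} (2006), 474--514.

\end{thebibliography}
\end{document}
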